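\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\subjclass[2020]{11G05, 11G40, 11R23}
\keywords{Elliptic curves, cyclotomic towers, Mazur--Tate elements, twisted $L$-values}

\begin{document}

\begin{abstract}
By theorems of Rohrlich and Kato, an elliptic curve over $\QQ$ has finitely generated Mordell--Weil group over the maximal abelian extension unramified outside a finite set of primes. We prove a result of this kind for infinite sets of primes. Let $E/\QQ$ be an elliptic curve without complex multiplication. For all but at most one of its quadratic twists $A$ of analytic rank zero, we find an infinite set of primes $P$ such that $L(A,\chi,1)\neq0$ for every character $\chi$ of odd order unramified outside $P$. Thus $A$ acquires no new point in any abelian extension of odd degree unramified outside $P$. We also treat most CM curves, with no exceptional twist, and we give infinitely many curves that acquire no new point in $\QQ(\mu_{p^\infty})$ for infinitely many primes $p$.
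\end{abstract}

\title[Elliptic curves over infinitely many cyclotomic towers]{On the Mordell--Weil groups of elliptic curves over infinitely many cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $A$ be an elliptic curve defined over $\QQ$. The points of $A$ over an abelian extension of $\QQ$ are governed by the values $L(A,\chi,1)$, where $\chi$ runs over the Dirichlet characters belonging to the extension. When only finitely many primes ramify, the works of Rohrlich \cite{Ro} and Kato \cite{Ka} show that these points form a finitely generated group. Much less is understood when infinitely many primes ramify. Quadratic subfields then have to be set aside, since root numbers can force infinitely many quadratic twists to vanish. Mazur and Rubin \cite{MR} conjecture that $A(F)$ is finitely generated for every real abelian field $F$ with only finitely many subfields of degree $2$, $3$ or $5$.

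This article concerns the following problem, to which their conjecture predicts a positive answer. \emph{Is there an infinite set of primes $P$ such that the theorem of Rohrlich and Kato holds for the compositum of all abelian extensions of odd degree unramified outside $P$?} The difficulty is that each $p\in P$ brings in characters whose order is small compared with their conductor, such as those of order $p$ and conductor $p^2$. These are out of reach of the known averaging methods. They also have to be multiplied by the infinitely many characters ramified at the other primes of $P$.

\subsection{Notation}
We identify characters of finite order of $\Gal(\overline{\QQ}/\QQ)$ with primitive Dirichlet characters. For a set $P$ of odd primes, $X(P)$ is the group of characters of odd order whose conductor is divisible only by primes of $P$, and $F_P$ is the field that they cut out. If every $p\in P$ is congruent to $3$ modulo $4$, then $F_P$ is the compositum of the real cyclotomic towers $\QQ(\mu_{p^\infty})^+$ for $p\in P$.

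We write $\ZZ[\chi]$ for the ring generated by the values of $\chi$, $\tau(\chi)$ for the Gauss sum, and $\omega(d)$ for the number of distinct prime factors of $d$. The odd part of $p-1$ is denoted by $n_p$. The twist of a curve $E$ by $\QQ(\sqrt D)$ is $E^D$, and twists are counted up to isomorphism over $\QQ$. Implied constants may depend on the curve.

\subsection{Known results}
For a finite set of primes, the situation is as follows.

\begin{theorem}\label{thm:known}
Let $A/\QQ$ be an elliptic curve.
\begin{enumerate}
\item If $P$ is a finite set of primes of good reduction, then $L(A,\chi,1)\ne0$ for all but finitely many $\chi$ whose conductor is divisible only by primes of $P$.
\item If $F/\QQ$ is a finite abelian extension and $L(A,\chi,1)\neq0$ for a character $\chi$ of $\Gal(F/\QQ)$, then the $\chi$-part of $A(F)$ is finite.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is the main theorem of \cite{Ro}, and part (2) is \cite[Corollary 14.3]{Ka}.
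\end{proof}

Chinta \cite{Ch} studied the dependence on the prime. By proving non-vanishing for characters of large order, he bounded the analytic rank of $A$ over $\QQ(\mu_p)$ by $O(p^{7/8+\epsilon})$. Dasgupta and Khan \cite{DK} lowered the exponent to $45/52$. See \cite{Pow,Stab} for recent rank bounds and for stabilisation in a compositum of finitely many towers. These rank bounds tend to infinity with $p$.

In the other direction, Fearnley, Kisilevsky and Kuwata \cite{FKK} used congruences with $L(A,1)$ to produce many non-vanishing twists of a fixed prime order. Kriz and Nordentoft \cite{KN} have taken this method much further. Such arguments select favourable characters, whereas our problem requires control of all the characters in $X(P)$.

\subsection{Main results}
Our first theorem solves the problem for all but at most one curve of analytic rank zero in each non-CM family of quadratic twists. Every such family contains infinitely many curves of analytic rank zero \cite{FH}.

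\begin{lthm}[Theorem \ref{thm:main}(1)]\label{thmA}
Let $E/\QQ$ be an elliptic curve without complex multiplication. For every quadratic twist $A$ of $E$ with $L(A,1)\neq0$, with at most one exception, there is an infinite set of primes $P$ such that
\begin{itemize}
\item $L(A,\chi,1)\neq0$ for every $\chi\in X(P)$;
\item $A(F_P)=A(\QQ)$.
\end{itemize}
With at most two exceptions, $P$ can be chosen to consist of primes congruent to $3$ modulo $4$.
\end{lthm}

The fields $F_P$ that we construct have no subfield of degree $2$, $3$ or $5$, so Theorem \ref{thmA} proves the conjecture of Mazur and Rubin for the pairs $(A,F_P)$. For CM curves there is no exceptional twist.

\begin{lthm}[Theorem \ref{thm:main}(2)]\label{thmB}
Let $A/\QQ$ be an elliptic curve with $L(A,1)\ne0$ and with complex multiplication by an order in a field other than $\QQ(\sqrt{-3})$. Then there is an infinite set of primes $P$ with the two properties listed in Theorem \ref{thmA}.
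\end{lthm}

We build $P$ one prime at a time. As in the work of Gupta--Murty \cite{GM} and Heath-Brown \cite{HB86} on primitive roots, we use primes $p$ for which $n_p$ has at most two prime factors, both large. Characters of nearly maximal order are handled analytically. For any other character, the vanishing of the $L$-value forces $p$, or a prime factor of $n_p$, to divide a value of a Mazur--Tate element. We exclude this by bounding either the coordinates or the norm of that value. The remaining obstruction is that a prime factor of $n_p$ may divide $a_p-2$. It cannot then divide $-a_p-2$, which is why at most one twist is lost.

When the quadratic character modulo $p$ can be controlled, the method reaches the odd characters as well. Let $R$ be the set consisting of $1$ and the primes $r\equiv5\pmod 8$ that are inert in $\QQ(\sqrt{-7})$.

\begin{lthm}[Theorem \ref{thm:full}]\label{thmC}
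Let $E=X_0(14)$. For every $r\in R$, with at most one exception, there are infinitely many primes $p$ such that $L(E^r,\chi,1)\neq0$ for every character $\chi$ of $p$-power conductor, and
\[E^r(\QQ(\mu_{p^\infty}))=E^r(\QQ).\]
\end{lthm}

\begin{remark}
All three theorems are unconditional. We do not expect the exceptional twists to exist, but we cannot rule them out. The method does not apply to curves of positive analytic rank or to curves with complex multiplication by $\QQ(\sqrt{-3})$. It also does not allow $P$ to be prescribed in advance, so the general conjecture of Mazur and Rubin remains open.
\end{remark}

\subsection{Organisation}
In \S\ref{sec:MT}, we recall Mazur--Tate elements and prove three lemmas on the divisibility of their values. In \S\ref{sec:prelim}, we treat characters of large order and explain how to pass from $L$-values to points. The primes from which $P$ is chosen are produced in \S\ref{sec:adm}. Theorems \ref{thmA} and \ref{thmB} are proved in \S\ref{sec:main}, and Theorem \ref{thmC} in \S\ref{sec:full}.

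\section{Mazur--Tate elements and their values}\label{sec:MT}
Throughout, $A/\QQ$ is an elliptic curve of conductor $N$ with newform $f=\sum a_nq^n$.

\subsection{Modular symbols}
For $x\in\QQ$, put $\lambda(x)=2\pi i\int_{i\infty}^xf(z)\,dz$. This function has period $1$, and satisfies $\lambda(-x)=\overline{\lambda(x)}$ and $\lambda(0)=L(A,1)$. By the Manin--Drinfeld theorem, we may fix $\Omega^\pm>0$ such that
\[[x]^+=\frac{\operatorname{Re}\lambda(x)}{\Omega^+}\qquad\text{and}\qquad[x]^-=\frac{\operatorname{Im}\lambda(x)}{\Omega^-}\]
are integers for all $x$. The continued fraction of $a/m$ expresses $\lambda(a/m)$ as a sum of $O(\log 2m)$ numbers from a fixed finite set \cite{Man}. Hence
\begin{equation}\label{eq:log}
[a/m]^\pm\ll\log 2m.
\end{equation}

\begin{defn}
Let $\chi$ be a character of $(\ZZ/m\ZZ)^\times$, not necessarily primitive, and let $\pm$ be the sign of $\chi(-1)$. We put
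\[\theta_m(\chi)=\sum_{a\in(\ZZ/m\ZZ)^\times}\chi(a)[a/m]^\pm\in\ZZ[\chi].\]
\end{defn}
Up to normalisation, this is the value at $\chi$ of the modular element of \cite{MT}. If $\chi$ is primitive modulo $m$, then \cite[(8.6)]{MTT} gives
\begin{equation}\label{eq:birch}
\theta_m(\chi)=\tau(\chi)\frac{L(A,\overline\chi,1)}{\Omega_\chi},
\end{equation}
where $\Omega_\chi=\Omega^+$ for even $\chi$ and $\Omega_\chi=i\Omega^-$ for odd $\chi$. Since $\theta_m(\chi)^\sigma=\theta_m(\chi^\sigma)$ for $\sigma\in\Gal(\overline\QQ/\QQ)$, we have $L(A,\chi,1)=0$ if and only if $\theta_m(\chi)=0$. In that case the $L$-values of all the conjugates of $\chi$ vanish too.

\subsection{Norm relations}
We need the following form of the standard relations of \cite{MT}.

\begin{lemma}\label{lem:norm}
Let $\psi$ be a character modulo $Q$ and let $p\nmid NQ$ be a prime. Put $\zeta=\psi(p)$, and let $n\geq2$.
\begin{enumerate}
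\item $\theta_{Qp}(\psi)=(a_p-\zeta-\zeta^{-1})\,\theta_Q(\psi)$.
\item $\theta_{Qp^n}(\psi)\equiv a_p^{n-2}\bigl(a_p^2-a_p(\zeta+\zeta^{-1})+1\bigr)\theta_Q(\psi)\pmod{p\ZZ[\psi]}$.
\item If $\eta$ is a non-trivial character modulo $p$, then $\theta_{Qp^n}(\psi\eta)\equiv a_p^{n-1}\theta_{Qp}(\psi\eta)\pmod{p\ZZ[\psi\eta]}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We omit the sign from the symbols. The Hecke relation at $p$ is
\[\sum_{j=0}^{p-1}\Bigl[\frac{x+j}{p}\Bigr]=a_p[x]-[px].\]
Take $x=a/Q$. Exactly one of the integers $a+jQ$ is divisible by $p$, and it contributes $[a\bar p/Q]$, where $p\bar p\equiv1\pmod Q$. We remove this term, multiply by $\psi(a)$ and sum over $a$ to obtain (1).

Now let $\eta$ be any character modulo $p$, and put $u_k=\theta_{Qp^k}(\psi\eta)$ for $k\geq1$. Taking $x=a/Qp^k$ gives
\[u_{k+1}=a_pu_k-\sum_{a\in(\ZZ/Qp^k\ZZ)^\times}\psi\eta(a)\Bigl[\frac{a}{Qp^{k-1}}\Bigr].\]
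For $k\ge2$, the last sum is $pu_{k-1}$. For $k=1$, it is $(p-1)\theta_Q(\psi)$ if $\eta$ is trivial, and $0$ otherwise. Together with (1), this proves (2) and (3).
\end{proof}

\subsection{Divisibility by a rational prime}
The first lemma is a form of the congruence used in \cite{FKK}.

\begin{lemma}\label{lem:cong}
Let $\ell$ be an odd prime. Let $\chi$ and $\xi$ be characters modulo $m$, where $\chi$ has order prime to $\ell$ and $\xi$ has order $\ell^k>1$. If $\theta_m(\chi\xi)=0$, then $\theta_m(\chi)\in\ell\ZZ[\chi]$.
\end{lemma}
\begin{proof}
The character $\xi$ is even. Writing its values as powers of a primitive $\ell^k$-th root of unity $z$, we find $G\in\ZZ[\chi][T]$ with $G(z)=\theta_m(\chi\xi)$ and $G(1)=\theta_m(\chi)$. The cyclotomic polynomial $\Phi_{\ell^k}$ is monic and irreducible over $\QQ(\chi)$, so it divides $G$ in $\ZZ[\chi][T]$. It remains to note that $\Phi_{\ell^k}(1)=\ell$.
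\end{proof}

The next lemma limits the primes that can occur. Comparisons between $p$ and the archimedean size of sums of modular symbols have been used to bound $\mu$-invariants by Chakravarthy, Geng--Zhai and Pa\c{s}ol--\c{T}urca\c{s}; see \cite[\S1]{PT}.

\begin{lemma}\label{lem:size}
Let $\chi$ be a character modulo $m$ of order $d$, and let $\ell$ be a prime. If $\theta_m(\chi)$ is a non-zero element of $\ell\ZZ[\chi]$, then
\[\ell\ll 2^{\omega(d)}\,\frac{\varphi(m)}{d}\,\log 2m.\]
\end{lemma}
\begin{proof}
Grouping the terms by the value of $\chi$, we write $\theta_m(\chi)=\sum_{z\in\mu_d}s_zz$. Each $s_z$ is a sum of $\varphi(m)/d$ symbols. The map from the group ring of $\mu_d$ onto $\ZZ[\chi]$ is the tensor product of the corresponding maps for the prime powers $r^k$ exactly dividing $d$. If $z$ is a primitive $r^k$-th root of unity, then
\[z^{(r-1)r^{k-1}+i}=-\sum_{j=0}^{r-2}z^{jr^{k-1}+i}\qquad(0\le i<r^{k-1}).\]
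So, for a prime power, each coordinate in the basis $1,z,\dots,z^{\varphi(r^k)-1}$ is a difference of two group ring coefficients. In the tensor product of these bases, each coordinate of $\theta_m(\chi)$ is therefore a signed sum of $2^{\omega(d)}$ of the $s_z$. One of the coordinates is a non-zero multiple of $\ell$, and the result follows from \eqref{eq:log}.
\end{proof}

The last lemma removes the Euler factors of Lemma \ref{lem:norm}. Here $\Nm$ is the norm from $\QQ(\psi)$ to $\QQ$.

\begin{lemma}\label{lem:euler}
Let $\psi$ be a character of order $d$ prime to $6$, and let $\zeta\in\mu_d$. Let $\ell\nmid d$ be a prime and let $t\not\equiv2\pmod\ell$ be an integer. If $\beta\in\ZZ[\psi]$ is non-zero and $(t-\zeta-\zeta^{-1})\beta\in\ell\ZZ[\psi]$, then
\[\ord_\ell\Nm(\beta)\geq\tfrac12[\QQ(\psi):\QQ].\]
\end{lemma}
\begin{proof}
Let $e$ be the order of $\zeta$. There are $\varphi(d)$ ring homomorphisms $\ZZ[\psi]\to\overline{\FF}_\ell$, and each primitive $e$-th root of unity is the image of $\zeta$ under $\varphi(d)/\varphi(e)$ of them. If $e=1$, none of them kills $t-\zeta-\zeta^{-1}$. If $e>1$, then $\varphi(e)\geq4$, while $T+T^{-1}=t$ has at most two solutions in $\overline\FF_\ell$. In both cases, at least half of the homomorphisms kill $\beta$. The number that kill $\beta$ is the sum of the residue degrees of the primes above $\ell$ containing $\beta$, which is at most $\ord_\ell\Nm(\beta)$.
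\end{proof}

\section{Preliminaries: Characters of large order and rational points}\label{sec:prelim}
\subsection{Characters of large order}
The following proposition is proved by Chinta's mollified version \cite{Ch} of Rohrlich's Galois average. We include the argument because we need it uniformly for composite conductors.

\begin{proposition}\label{prop:large}
Let $\chi$ be a primitive character of conductor $m$ prime to $N$ and of order $d\geq m^{9/10}$. If $m$ is sufficiently large in terms of $A$, then $L(A,\chi,1)\neq0$.
\end{proposition}
\begin{proof}
Let $c(n)$ be the average of $\chi^j(n)$ over $j\in(\ZZ/d\ZZ)^\times$. If $\chi(n)$ is a root of unity of order $e$, then $c(n)=\mu(e)/\varphi(e)$. This happens for $\varphi(e)\varphi(m)/d$ classes modulo $m$, so
\[B:=\sum_{n\bmod m}|c(n)|=2^{\omega(d)}\frac{\varphi(m)}d\ll m^{1/10+\epsilon}.\]
Here and below, $\epsilon>0$ is arbitrarily small and may change from line to line.

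Put $U=m^{1/4}$ and $Y=m^{3/2}$, and let $w$ be the root number of $A$. The functional equation gives
\begin{equation}\label{eq:afe}
L(A,\chi,1)=\sum_{n\ge1}\frac{a_n\chi(n)}ne^{-2\pi n/Y}+w\chi(N)\frac{\tau(\chi)^2}m\sum_{n\ge1}\frac{a_n\overline\chi(n)}ne^{-2\pi nY/(Nm^2)}.
\end{equation}
Write $L(A,s)^{-1}=\sum b_kk^{-s}$, and recall that $a_n,b_n\ll n^{1/2+\epsilon}$. We multiply \eqref{eq:afe} by $\sum_{k\le U}b_k\chi(k)/k$ and average over the conjugates of $\chi$.

The first sum becomes $\sum_n h_nc(n)/n$, where
\[h_n=\sum_{kl=n,\ k\le U}b_ka_le^{-2\pi l/Y}.\]
We have $h_1=1+O(1/Y)$, and $h_n\ll n^{3/2+\epsilon}/Y$ for $1<n\le U$. So the terms with $n\le U$ contribute $1+O(1/m)$. For all $n$, we have $h_n/n\ll n^{-1/2+\epsilon}e^{-2\pi n/(UY)}$. This majorant is decreasing, so its sum over the $n>U$ in one class modulo $m$ is
\[\ll U^{-1/2+\epsilon}+\frac{(UY)^{1/2+\epsilon}}m\ll m^{-1/8+\epsilon}.\]
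Thus the terms with $n>U$ contribute $O(Bm^{-1/8+\epsilon})$.

For the second sum, write $\tau(\chi)^2=\sum_{r\bmod m}\chi(r)S(1,r;m)$, where the Kloosterman sums $S(1,r;m)$ are $O(m^{1/2+\epsilon})$ by Weil's bound. For $k$ and $n$ prime to $m$, the average of $\chi(Nk)\overline\chi(n)\tau(\chi)^2/m$ is
\[\frac1m\sum_{r\bmod m}c(Nk\bar nr)S(1,r;m)\ll Bm^{-1/2+\epsilon}.\]
Summing trivially over $k$ and $n$, we get a contribution
\[\ll Bm^{-1/2+\epsilon}\,U^{1/2}\,(m^2/Y)^{1/2}=Bm^{-1/8+\epsilon}.\]

The whole average is therefore $1+O(m^{-1/40+\epsilon})$. For large $m$, some conjugate of $\chi$ has a non-zero $L$-value, and hence so does $\chi$.
\end{proof}

\subsection{From $L$-values to points}
\begin{lemma}\label{lem:points}
Let $P$ be a set of primes of good reduction for $A$, all greater than $163$. Let $F/\QQ$ be an abelian extension in which no prime outside $P$ ramifies. If $L(A,\chi,1)\ne0$ for every character $\chi$ of finite order of $\Gal(F/\QQ)$, then $A(F)=A(\QQ)$.
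\end{lemma}
\begin{proof}
By Theorem \ref{thm:known}(2), $A(F)$ is a torsion group. Let $T\in A(F)$ have order a power of a prime $\ell$. If $\ell\notin P$, then $\QQ(T)$ is unramified at the primes of $P$, since $A$ has good reduction there. It is unramified at the other primes because it lies in $F$, so $\QQ(T)=\QQ$.

If $\ell\in P$, then $A[\ell]$ is irreducible by Mazur's theorem \cite{Maz}. Being odd, it is absolutely irreducible, so $\QQ(A[\ell])$ is not abelian over $\QQ$. The Galois submodule $A(F)[\ell]$ is thus zero, and $T=0$.
\end{proof}

\section{Admissible primes}\label{sec:adm}
We call a set of primes \emph{sparse} if, for some $\delta>0$, it has $O(x^{1-\delta})$ elements up to $x$. A finite union of sparse sets is sparse.

\subsection{Almost safe primes}
\begin{defn}
A prime $p$ is \textbf{almost safe} if $p>1000$, $p\not\equiv1\pmod8$, and $n_p$ is either a prime or a product of two primes $\ell_1>p^{1/4}$ and $\ell_2>3\sqrt p$.
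\end{defn}
For such $p$, we have $n_p\geq(p-1)/4$. Every prime factor of $n_p$ exceeds $p^{1/4}>5$, and the largest exceeds $3\sqrt p$. These primes are supplied by the following theorem of Heath-Brown.

\begin{theorem}\label{thm:HB}
Let $K\in\{2,4\}$, and let $u,v$ be coprime integers such that $K\mid u-1$, $16\mid v$ and $\gcd((u-1)/K,v)=1$. There are $\alpha>1/4$ and $\delta>0$ with the following property. For large $x$, there are $\gg x/(\log x)^2$ primes $p\le x$ with $p\equiv u\pmod v$ for which $n=(p-1)/K$ is either a prime or a product of two primes $\ell_1\ell_2$ with $n^\alpha\le\ell_1\le n^{1/2-\delta}$.
\end{theorem}
\begin{proof}
This is \cite[Lemma 1]{HB86}.
\end{proof}
All but finitely many of the primes in Theorem \ref{thm:HB} are almost safe.

\begin{lemma}\label{lem:class}
Let $D\neq1$ be a square-free integer and let $s=\pm1$, with $(D,s)\neq(-3,1)$. The set of almost safe primes $p$ with $\leg Dp=s$ is not sparse. Unless $(D,s)$ is $(3,-1)$ or $(-1,1)$, this remains true if we also require $p\equiv3\pmod4$.
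\end{lemma}
\begin{proof}
We apply Theorem \ref{thm:HB} with $v=48|D|$, noting that $\leg Dp$ depends only on $p$ modulo $v$. For the pairs $(3,-1)$ and $(-1,1)$, take $K=4$ and $u=5$.

Otherwise take $K=2$. The hypotheses hold whenever $u\equiv3\pmod4$ and $u\not\equiv0,1$ modulo each odd prime factor of $v$. If $D$ has a prime factor $r\geq5$, we obtain both values of $\leg Dp$ by letting $u$ be either $4$ or a non-residue modulo $r$. If $D$ is even, we obtain both values by varying $u$ modulo $8$. This leaves the pairs $(-1,-1)$, $(3,1)$ and $(-3,-1)$, for which $u=11$ works.
\end{proof}

\subsection{Conditions on the trace of Frobenius}
\begin{defn}
An almost safe prime $p$ is \textbf{admissible} for $A$ if $p\nmid N$, $a_p\notin\{0,1\}$ and $\gcd(n_p,a_p-2)=1$.
\end{defn}

\begin{lemma}\label{lem:twist}
Assume that $A$ has no complex multiplication, and let $D\ne1$ be square-free. Outside a sparse set, every almost safe prime $p$ with $\leg Dp=-1$ is admissible for $A$ or for $A^D$.
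\end{lemma}
\begin{proof}
There are $O(x^{3/4})$ primes $p\le x$ with $a_p=0$ by \cite{El}. We discard these and the bad primes of the two curves. The traces of Frobenius of $A$ and $A^D$ at $p$ are then $a_p$ and $-a_p$.

If $|a_p|\le2$, then $p$ is admissible for the curve with negative trace, because $n_p$ is prime to $6$. If $|a_p|\geq3$, then $a_p-2$ and $-a_p-2$ are non-zero and have absolute value at most $2\sqrt p+2<3\sqrt p$. So the largest prime factor of $n_p$ divides neither of them. Their sum is $-4$, so the other prime factor, if there is one, divides at most one of them.
\end{proof}

\begin{proposition}\label{prop:nonCM}
Let $E/\QQ$ be an elliptic curve without complex multiplication. There is at most one quadratic twist of $E$ whose set of admissible primes is sparse. There are at most two whose set of admissible primes congruent to $3$ modulo $4$ is sparse.
\end{proposition}
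\begin{proof}
Two distinct twists have the form $A$ and $A^D$ with $D\neq1$ square-free. By Lemmas \ref{lem:class} and \ref{lem:twist}, their sets of admissible primes cannot both be sparse. The same holds for the primes congruent to $3$ modulo $4$, unless $D=3$.
\end{proof}

\begin{proposition}\label{prop:CM}
Assume that $A$ has complex multiplication by an order in a field $M\neq\QQ(\sqrt{-3})$. Then its set of admissible primes is not sparse.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:class}, the set of almost safe primes $p\nmid N$ that split in $M$ is not sparse. It suffices to show that only $O(x^{3/4})$ of those in $(x,2x]$ fail to be admissible. Such a prime is ordinary, so $a_p\ne0$, and there is $\pi\in\mathcal O_M$ of trace $a_p$ and norm $p$. There are $O(\sqrt x)$ elements of $\mathcal O_M$ of trace $1$ and norm at most $2x$, which disposes of the case $a_p=1$.

Suppose that a prime $\ell$ divides both $n_p$ and $a_p-2$. Then $\ell>x^{1/4}$ and
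\[(\pi-1)^2=(a_p-2)\pi-(p-1)\in\ell\mathcal O_M.\]
For large $x$, the prime $\ell$ is unramified in $M$, so $\pi-1$ is a non-zero element of $\ell\mathcal O_M$. This leaves $O(x/\ell^2)$ possibilities for $\pi$, and hence for $p$. The sum over $\ell>x^{1/4}$ is $O(x^{3/4})$.
\end{proof}

\section{Non-vanishing over infinitely many towers}\label{sec:main}
\subsection{Adding one prime}
We say that a set $S$ of admissible primes is \emph{stable} if $L(A,\psi,1)\neq0$ for every $\psi\in X(S)$. The empty set is stable exactly when $L(A,1)\ne0$.

If a primitive character has odd conductor $m$ and $r^k$ exactly divides $m$, then $r^{k-1}$ divides its order $d$. Therefore
\begin{equation}\label{eq:order}
d\geq m\Big/\prod_{r\mid m}r.
\end{equation}

\begin{proposition}\label{prop:step}
Let $S$ be a finite stable set. Then $S\cup\{p\}$ is stable for all admissible primes $p$ outside a sparse set.
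\end{proposition}
\begin{proof}
In this proof, constants may depend on $S$, and $x$ is large in terms of $A$ and $S$. Put $C=\prod_{r\in S}r$. The order of any $\psi\in X(S)$ is composed of primes dividing $\prod_{r\in S}rn_r$. In particular, it is prime to $6$ and has no prime factor above $x^{1/4}$.

\smallskip
\emph{The primes to be discarded.} If $\psi\in X(S)$ has conductor $Q$, then $\theta_Q(\psi)\neq0$ because $S$ is stable. Let $\cB$ be the set of primes $\ell>x^{1/4}$ such that
\begin{equation}\label{eq:bad}
\ord_\ell\Nm(\theta_Q(\psi))\geq\tfrac12[\QQ(\psi):\QQ]
\end{equation}
for some $\psi\in X(S)$ of conductor $Q\le x^{11}$.

By \eqref{eq:log}, every conjugate of such a $\theta_Q(\psi)$ has absolute value at most $x^{12}$. So, for a given $\psi$, at most $96$ primes $\ell>x^{1/4}$ satisfy \eqref{eq:bad}. These primes depend only on the Galois orbit of $\psi$. The order $d$ of $\psi$ is at least $Q/C$ by \eqref{eq:order}, and its prime factors lie in a fixed finite set, so the orbit has $\varphi(d)\gg Q$ elements. Thus there are $O(1)$ orbits of each conductor. There are $O((\log x)^{|S|})$ conductors $Q\le x^{11}$, and hence
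\[|\cB|\ll(\log x)^{|S|}.\]

We discard the primes $p\in(x,2x]$ for which $p(p-1)$ is divisible by an element of $\cB$. Their number is $O(x^{3/4}(\log x)^{|S|})$. As $x$ runs over the powers of $2$, the discarded primes form a sparse set.

\smallskip
\emph{The remaining primes.} Let $p\in(x,2x]$ be admissible and not discarded. Let $\chi\in X(S\cup\{p\})$ be ramified at $p$, with conductor $m>x$. We write
\[\chi=\psi\eta\xi,\]
where $\psi\in X(S)$ has conductor $Q$, $\eta$ is a character modulo $p$ of order dividing $n_p$, and $\xi$ has $p$-power order and conductor. The order of $\eta$ is $1$, a prime, or $n_p$. If $\xi=1$, then $m=Qp$, and otherwise $m=Qp^n$ with $n\ge2$. We show that $L(A,\chi,1)\neq0$ by considering five cases. In the last four, we assume that $m\le x^{11}$.

\smallskip
\emph{Case 1: $m>x^{11}$.} By \eqref{eq:order}, the order of $\chi$ is at least $m/(2Cx)\geq m^{9/10}$, and Proposition \ref{prop:large} applies.

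\smallskip
\emph{Case 2: $\xi=1$ and $\eta$ has order $n_p$.} The orders of $\psi$ and $\eta$ are coprime. So the order of $\chi$ is at least $Q(p-1)/(4C)\geq m^{9/10}$, and Proposition \ref{prop:large} applies again.

\smallskip
\emph{Case 3: $\xi=1$ and $\eta$ has prime order $\ell$.} Here $\ell>x^{1/4}$. If $L(A,\chi,1)=0$, then Lemmas \ref{lem:cong} and \ref{lem:norm}(1) give
\[\bigl(a_p-\psi(p)-\psi(p)^{-1}\bigr)\theta_Q(\psi)\in\ell\ZZ[\psi].\]
Since $p$ is admissible, $a_p\not\equiv2\pmod\ell$. Lemma \ref{lem:euler} then shows that $\ell\in\cB$. This is impossible, because $\ell\mid p-1$.

\smallskip
\emph{Case 4: $\xi\neq1$ and $\eta=1$.} By admissibility and the Hasse bound, $a_p\not\equiv0,1\pmod p$. Choose an integer $t\equiv a_p+a_p^{-1}\pmod p$. Then $t-2\equiv(a_p-1)^2/a_p\not\equiv0\pmod p$. If $L(A,\chi,1)=0$, then Lemmas \ref{lem:cong} and \ref{lem:norm}(2) give
\[\bigl(t-\psi(p)-\psi(p)^{-1}\bigr)\theta_Q(\psi)\in p\ZZ[\psi].\]
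Lemma \ref{lem:euler} shows that $p\in\cB$, which we have excluded.

\smallskip
\emph{Case 5: $\xi\neq1$ and $\eta\neq1$.} The character $\psi\eta$ is primitive modulo $Qp$, and $\theta_{Qp}(\psi\eta)\neq0$ by Cases 2 and 3. Suppose that $L(A,\chi,1)=0$. Since $p\nmid a_p$, Lemmas \ref{lem:cong} and \ref{lem:norm}(3) give
\[\theta_{Qp}(\psi\eta)\in p\ZZ[\psi\eta].\]
The order of $\psi\eta$ is at least $Qx^{1/4}/C$ and has $O(1)$ distinct prime factors. Lemma \ref{lem:size} therefore gives
\[p\ll\frac{Qp}{Qx^{1/4}}\log(2Qp)\ll x^{3/4}\log x,\]
which contradicts $p>x$.
\end{proof}

\subsection{Proof of Theorems \ref{thmA} and \ref{thmB}}
\begin{theorem}\label{thm:main}
Consider the following property of an elliptic curve $A/\QQ$.
\begin{itemize}
\item[$(*)$] There is an infinite set of primes $P$ such that $L(A,\chi,1)\neq0$ for all $\chi\in X(P)$, and $A(F_P)=A(\QQ)$.
\end{itemize}
\begin{enumerate}
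\item If $E/\QQ$ has no complex multiplication, then $(*)$ holds for all but at most one of its quadratic twists $A$ with $L(A,1)\neq0$. For all but at most two of them, it holds with a set of primes congruent to $3$ modulo $4$.
\item If $L(A,1)\neq0$ and $A$ has complex multiplication by an order in a field other than $\QQ(\sqrt{-3})$, then $(*)$ holds.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $L(A,1)\neq0$ and that $\Sigma$ is a set of admissible primes for $A$ which is not sparse. By Propositions \ref{prop:nonCM} and \ref{prop:CM}, it is enough to prove that $(*)$ holds with $P\subset\Sigma$.

The empty set is stable. Applying Proposition \ref{prop:step} repeatedly, we find primes $p_1<p_2<\cdots$ in $\Sigma$ such that $\{p_1,\dots,p_k\}$ is stable for every $k$. Let $P$ be the set of all the $p_k$. Each $\chi\in X(P)$ lies in $X(\{p_1,\dots,p_k\})$ for some $k$, so $L(A,\chi,1)\neq0$. Lemma \ref{lem:points} gives $A(F_P)=A(\QQ)$.
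\end{proof}

\section{Extension to the full cyclotomic tower}\label{sec:full}
In this section, $E$ is the curve $X_0(14)$, given by $y^2+xy+y=x^3+4x-6$. For an odd prime $q$, we write $\rho_q$ for the quadratic character modulo $q$.

\subsection{The quadratic character}
The next lemma is a $2$-adic computation of the type carried out by Zhai \cite{Zh} and Cai--Li--Zhai \cite{CLZ}.

\begin{lemma}\label{lem:14}
Let $r\in R$, and let $p\equiv3\pmod8$ be a prime inert in $\QQ(\sqrt{-7})$. Then $L(E^r,1)\neq0$ and $L(E^r,\rho_p,1)\neq0$.
\end{lemma}
\begin{proof}
In this proof, $\lambda$ and $a_q$ refer to $E$. By \cite[curve 14A1]{Cr}, the period lattice of the newform of $E$ has the form $\ZZ\Omega+\ZZ(\Omega+i\Omega')/2$ with $\Omega,\Omega'>0$, and $\lambda(0)=\Omega/6$. If $m$ is prime to $14$, the cusps $a/m$ and $0$ are equivalent under $\Gamma_0(14)$. Hence
\[\lambda(a/m)=\frac\Omega6+\frac{s(a/m)\,\Omega+t(a/m)\,i\Omega'}2,\]
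where $s$ is an even and $t$ an odd integer-valued function, and $s\equiv t\pmod2$.

For $m>1$, let $S_m(\chi)=\sum\chi(a)s(a/m)$ if $\chi$ is even, and $T_m(\chi)=\sum\chi(a)t(a/m)$ if $\chi$ is odd. Both sums run over $(\ZZ/m\ZZ)^\times/\{\pm1\}$. Then
\[\sum_{a\in(\ZZ/m\ZZ)^\times}\chi(a)\lambda(a/m)=\begin{cases}\Omega\,\bigl(S_m(1)+\varphi(m)/6\bigr)&\text{if $\chi=1$,}\\ \Omega\,S_m(\chi)&\text{if $\chi\ne1$ is even,}\\ i\Omega'\,T_m(\chi)&\text{if $\chi$ is odd,}\end{cases}\]
and the left-hand side is $\Omega_\chi\theta_m(\chi)$.

The curve $E$ is isomorphic to $Y^2=X(X^2+13X+128)$, and the quadratic factor has discriminant $-7^3$. Let $q$ be an odd prime modulo which both $-7$ and $2$ are non-residues. Then $(0,0)$ is the only point of order $2$ in $E(\FF_q)$. It is not divisible by $2$, since its image $128$ under the descent map to $\FF_q^\times/\FF_q^{\times2}$ is non-trivial. Thus $q+1-a_q\equiv2\pmod4$. By Lemma \ref{lem:norm}(1), $S_q(1)=(a_q-q-1)/6$, which is odd.

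Taking $q=p$, we see that $a_p\equiv2\pmod4$ and that $T_p(\rho_p)\equiv S_p(1)\pmod 2$ is odd. This proves the lemma for $r=1$. Suppose now that $r$ is prime. Taking $q=r$, we see that $a_r\equiv0\pmod4$ and that $S_r(\rho_r)$ is odd, so $L(E^r,1)\neq0$. Lemma \ref{lem:norm}(1) also gives
\begin{align*}
S_{pr}(1)&=\tfrac16\bigl((a_p-2)(a_r-2)-(p-1)(r-1)\bigr)\equiv0\pmod4,\\
S_{pr}(\rho_r)&=(a_p-2\rho_r(p))\,S_r(\rho_r)\equiv0\pmod4,\\
T_{pr}(\rho_p)&=(a_r-2\rho_p(r))\,T_p(\rho_p)\equiv2\pmod4.
\end{align*}
Let $H$ be the group of units $a$ modulo $pr$ with $\rho_p(a)=\rho_r(a)=1$. Choosing representatives modulo $\pm1$ with $\rho_p(a)=1$, we find
\[T_{pr}(\rho_p)+T_{pr}(\rho_p\rho_r)=2\sum_{a\in H}t\Bigl(\frac a{pr}\Bigr)\equiv2\sum_{a\in H}s\Bigl(\frac a{pr}\Bigr)=S_{pr}(1)+S_{pr}(\rho_r)\pmod4.\]
Hence $T_{pr}(\rho_p\rho_r)\equiv2\pmod4$, and $L(E^r,\rho_p,1)=L(E,\rho_p\rho_r,1)\neq0$.
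\end{proof}

We return to an arbitrary curve $A$. The integer $\theta_p(\rho_p)$ can have size about $\sqrt p$. However, it is essentially a square, so its prime factors are much smaller.

\begin{lemma}\label{lem:square}
Let $\delta>0$, and fix a class modulo $8N$ that is prime to $2N$ and congruent to $3$ modulo $4$. For the primes $p$ in this class, outside a sparse set, the integer $\theta_p(\rho_p)$ is either zero or has no prime factor larger than $p^{1/4+\delta}$.
\end{lemma}
\begin{proof}
We use the following theorem of Waldspurger \cite{Wa81,Wa85}. As $\Delta$ runs over the negative fundamental discriminants in a fixed class modulo $8N$ prime to $2N$, the ratio of any two non-zero numbers $\sqrt{|\Delta|}\,L(A^\Delta,1)$ is the square of a rational number. By \eqref{eq:birch}, it follows that
\[\theta_p(\rho_p)=\frac{\sqrt p\,L(A,\rho_p,1)}{\Omega^-}=\kappa\,c_p^2,\]
where $c_p\in\ZZ$ and $\kappa$ is a square-free integer independent of $p$.

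The approximate functional equation and the quadratic large sieve \cite{HB95} give the standard bound $\sum_{p\le x}|L(A,\rho_p,1)|^2\ll x^{1+\epsilon}$. So $|L(A,\rho_p,1)|\le p^\delta$ outside a sparse set, and then $c_p\ll p^{1/4+\delta/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
\begin{theorem}\label{thm:full}
For every $r\in R$, with at most one exception, there are infinitely many primes $p$ such that $L(E^r,\chi,1)\neq0$ for all $\chi$ of $p$-power conductor, and $E^r(\QQ(\mu_{p^\infty}))=E^r(\QQ)$.
\end{theorem}
\begin{proof}
Let $r\neq r'$ be elements of $R$. We show that the conclusion holds for one of them. Put $D=rr'$ and $v=336D$. Choose $u$ such that
\[u\equiv3\pmod{16},\qquad u\equiv2\pmod3,\qquad u\equiv3\pmod7,\qquad\leg uD=-1,\]
and $u\not\equiv1$ modulo each prime factor of $D$. Theorem \ref{thm:HB} applies with $K=2$. It gives $\delta\in(0,1/2)$ and a set of almost safe primes $p\equiv u\pmod v$, which is not sparse, such that every prime factor of $n_p$ exceeds $p^{1/4+\delta}$.

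These primes satisfy the hypotheses of Lemma \ref{lem:14}, and $\leg Dp=-1$. The curve $E$ has no complex multiplication. By Lemma \ref{lem:twist}, we can therefore choose $A\in\{E^r,E^{r'}\}$ so that the primes of our set that are admissible for $A$ do not form a sparse set. We have $L(A,1)\neq0$ and $\theta_p(\rho_p)\neq0$ by Lemma \ref{lem:14}.

We now apply Proposition \ref{prop:step} with $S=\emptyset$, and Lemma \ref{lem:square} to each relevant class modulo $8N$. After removing a sparse set, we are left with infinitely many of these admissible primes $p$, for which
\begin{itemize}
\item[(i)] $L(A,\chi,1)\neq0$ for all $\chi\in X(\{p\})$;
\item[(ii)] $\theta_p(\rho_p)$ is prime to $pn_p$.
\end{itemize}

Let $p$ be a large such prime. Since $p\equiv3\pmod4$, (i) covers all the even characters of $p$-power conductor. An odd character has the form $\chi=\rho_p\eta\xi$, where $\eta$ is a character modulo $p$ of order dividing $n_p$ and $\xi$ has $p$-power order.

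Suppose first that $\xi=1$. If $\eta=1$, then $L(A,\chi,1)\ne0$ by Lemma \ref{lem:14}. If $\eta$ has prime order, the same follows from Lemma \ref{lem:cong} and (ii). If $\eta$ has order $n_p$, it follows from Proposition \ref{prop:large}.

Suppose next that $\xi\neq1$ and $L(A,\chi,1)=0$. By Lemmas \ref{lem:cong} and \ref{lem:norm}(3), the non-zero element $\theta_p(\rho_p\eta)$ lies in $p\ZZ[\rho_p\eta]$. If $\eta=1$, this contradicts (ii). If $\eta\neq1$, then $\rho_p\eta$ has order greater than $p^{1/4}$, with at most three prime factors. Lemma \ref{lem:size} gives $p\ll p^{3/4}\log p$, which is false for large $p$.

Thus all the $L$-values are non-zero, and Lemma \ref{lem:points} gives $A(\QQ(\mu_{p^\infty}))=A(\QQ)$.
\end{proof}

\end{document}
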